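\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\ii}{\mathrm i}
\newcommand{\tm}{\mathtt m}
\newcommand{\td}{\mathtt d}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cW}{\mathcal W}
\newcommand{\e}{\varepsilon}

\begin{document}

\title{The optimal stability time for the Beam equation in Gevrey classes}
\author{Claude}
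\date{Autonomous unpublished manuscript}

\begin{abstract}
We study how long small solutions of the cubic beam equation on the circle stay small in a
Gevrey or analytic norm. When the mass is replaced by a random Fourier multiplier, we prove that
almost surely the Gevrey stability time of the ball of radius $\delta$ satisfies
$\ln T(\delta)\asymp(\ln\delta)^2/\ln\ln(1/\delta)$ for all small $\delta$. This is the time scale
predicted by Bourgain. Its optimality was known only for specially designed nonlocal Hamiltonians
with specially chosen frequencies. For the equation with a constant mass, and almost every value
of the mass, we prove $\ln T(\delta)\le|\ln\delta|^{61}$ in every Gevrey or analytic class, so that no
estimate of Nekhoroshev type holds. In both cases we construct solutions whose norm grows from
$\delta$ to $1/\delta$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

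The object of this paper is the cubic beam equation
\begin{equation}\label{beam}
\partial_{tt}\psi+\partial_{xxxx}\psi+\mathtt M\psi+\varsigma\psi^3=0\,,\qquad x\in\T:=\R/2\pi\Z\,,
\end{equation}
where $\psi$ is real, $\varsigma=\pm1$, and $\mathtt Me^{\ii jx}=\tm_{|j|}e^{\ii jx}$ with $\tm_j\in[1,2]$.
We treat two cases:
\begin{itemize}
\item[$(\mathtt R)$] \emph{random multiplier}: $\tm_0,\tm_1,\dots$ are independent and uniform in $[1,2]$;
\item[$(\mathtt M)$] \emph{constant mass}: $\tm_j=\tm$ for all $j$.
\end{itemize}
The linear frequencies are $\omega_j=\sqrt{j^4+\tm_{|j|}}$. Given $s>0$ and $0<\theta\le1$, we measure a
solution by
\begin{equation}\label{norm}
\|u\|_s^2:=\sum_{j\in\Z}e^{2s|j|^\theta}|u_j|^2\in[0,\infty]\,,\qquad
u_j:=\tfrac1{\sqrt2}\big(\omega_j^{1/2}\psi_j-\ii\,\omega_j^{-1/2}\partial_t\psi_j\big)\,,
\end{equation}
where $\psi_j$ are the Fourier coefficients of $\psi$. This is a Gevrey norm if $\theta<1$ and an
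analytic norm if $\theta=1$. Small solutions are global in the energy space. The \emph{stability time}
$T(\delta)$ is the supremum of the $T$ such that $\|u(0)\|_s\le\delta$ implies $\|u(t)\|_s\le2\delta$ for
$|t|\le T$. We want to find its size as $\delta\to0$.

Lower bounds come from Birkhoff normal forms. In Sobolev spaces they are polynomial in
$1/\delta$, see \cite{Bam,BG}. For Schr\"odinger equations with a convolution potential, times
$\exp(|\ln\delta|^{1+b})$ with $0<b<1$ were obtained by Faou and Gr\'ebert \cite{FG} for analytic data and by
Biasco, Massetti and Procesi \cite{BMP} for Gevrey data. Feola and Massetti \cite{FM} asked for the
optimal stability time of the beam equation with constant mass. They proved super-polynomial
lower bounds, for almost every mass, in a class lying between the Sobolev and the Gevrey ones.

All these times are much shorter than the times $\exp(\delta^{-b})$ of finite dimensional Nekhoroshev
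theory \cite{Nek,Pos}. Bourgain \cite[(2.14)]{Bou04} suggested that for a PDE with independent random
frequencies the correct scale is
\begin{equation}\label{bourgain}
\exp\Big(c\,\frac{\ln^2(1/\delta)}{\ln\ln(1/\delta)}\Big)\,.
\end{equation}
Its optimality is stated as a conjecture in \cite{BCGW}, where \eqref{bourgain} is reached for most small Gevrey
solutions of the Schr\"odinger--Poisson equation. Recently Yu and Li \cite{YL} proved the lower
bound \eqref{bourgain} for all small Gevrey data in a general class of equations on the circle, and showed that it
cannot be improved \emph{within that class}. Their example is a nonlocal Hamiltonian, assembled from
finite dimensional invariant blocks, in which both the frequencies and the couplings are chosen so
as to produce growth along a sequence $\delta_n\to0$. The perturbation is also part of the
construction in the high dimensional examples of \cite{BK}. These results leave open the behaviour of a
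\emph{given} PDE with \emph{typical} frequencies. For given PDEs, growth of norms has been obtained
from resonances of fixed order, see e.g. \cite{CKSTT,GT,Gua}. Here the order has to tend to infinity as $\delta\to0$.

\medskip
We now state our results. We set $s_*:=(19/20)^\theta s<s$.

\begin{theorem}{\bf (Optimal stability time).}\label{thmR}
Consider case $(\mathtt R)$ and let $s>0$, $0<\theta<1$. There are $0<c<C$, depending only on $s,\theta$,
such that almost surely, for every sufficiently small $\delta$,
\begin{equation}\label{twosided}
\exp\Big(c\,\frac{\ln^2(1/\delta)}{\ln\ln(1/\delta)}\Big)\le T(\delta)\le
T_+(\delta):=\exp\Big(C\,\frac{\ln^2(1/\delta)}{\ln\ln(1/\delta)}\Big)\,.
\end{equation}
More precisely, there is a solution of \eqref{beam}, whose initial datum is a trigonometric polynomial, with
\begin{equation}\label{growth}
\|u(0)\|_s\le\delta\,,\qquad \|u(t)\|_{s_*}\ge1/\delta\quad\text{for some }\ 0<t\le T_+(\delta)\,.
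\end{equation}
If $\theta=1$, then for every $\e>0$ the last assertion holds with $T_+(\delta)=\exp(|\ln\delta|^{2+\e})$.
\end{theorem}

We say that $\tm$ has \emph{finite type} if for every $d$ there are $c,C>0$ such that $|Q(\tm)|\ge cK^{-C}$ for
all nonzero integer polynomials $Q$ of degree at most $d$ with coefficients bounded by $K$. These are
Mahler's $S$- and $T$-numbers. They include almost all real numbers, and for instance $\pi/2$ and
$e/2$, see \cite[Chapter 3]{Bug}.

\begin{theorem}{\bf (Quasi-polynomial instability for constant mass).}\label{thmM}
Consider case $(\mathtt M)$ with $\tm\in[1,2]$ of finite type, and let $s>0$, $0<\theta\le1$. For every
sufficiently small $\delta$ there is a solution of \eqref{beam}, whose initial datum is a trigonometric
polynomial, satisfying \eqref{growth} with $T_+(\delta)=\exp(|\ln\delta|^{61})$. In particular
$T(\delta)\le\exp(|\ln\delta|^{61})$.
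\end{theorem}

\subsection*{Remarks on Theorems \ref{thmR} and \ref{thmM}}
\begin{enumerate}[a)]
\item \emph{What is new}. The new statements are the upper bounds and \eqref{growth}. They show that the origin is
Lyapunov unstable in all Gevrey and analytic norms, and that $T(\delta)\ge\exp(\delta^{-b})$ fails for every
$b>0$. The lower bound in \eqref{twosided} is essentially a case of \cite[Theorem 1.1]{YL}. We include its short proof.

\item \emph{What is not proved}. The exponent $61$ is not optimized, and we do not determine the sharp
exponent in case $(\mathtt M)$. For $\theta=1$ we prove only upper bounds. Our argument does not cover the
Sobolev and logarithmic weights of \cite{FM}. The unstable data are very special, and the energy
which they send to higher modes is tiny.

\item \emph{The mechanism}. Since $6+3-2=7$ and $6^2+3^2+2^2=7^2$, four \emph{hard} modes near
$6\Lambda,3\Lambda,-2\Lambda,7\Lambda$ can be almost resonant. Here $\Lambda$ is a power of $|\ln\delta|$, so the mismatch is far
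larger than any nonlinear frequency shift. We reduce it to $\delta^4$ by adding $n$ \emph{soft} modes of lower
frequency. In case $(\mathtt R)$ this needs $n\sim|\ln\delta|/\ln|\ln\delta|$, and a resonance of order $n$ acts on
times $\delta^{-Cn}$, which is \eqref{bourgain}. The rest of the mismatch is removed by exciting the zero mode.
The soft actions are used to avoid all competing resonances.

\item \emph{The main difficulty}. The coefficient of the resonant monomial is a sum of about $n!$ terms, and it must be
bounded from below. The variables $u_k$ and $\bar u_{-k}$ have the same momentum and opposite
frequencies. Hence, whatever signs the frequency relation requires, all soft factors can be given
\emph{positive momentum}. Then every intermediate denominator is large and has a known sign.

\item \emph{Borrowed tools}. We modulate frequencies by actions as in \cite{KP}. The use of the twist to
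create resonances near a non-resonant equilibrium goes back at least to \cite{Dou}. Lemma \ref{averaging} is a
version of the normal form lemma of \cite{Pos}, and tree expansions are classical in KAM theory \cite{Gal}.
Proposition \ref{propR} uses the second moment method for random subset sums, as in \cite{KKLO}.
Lemma \ref{digit} combines the pigeonhole solution of the Prouhet--Tarry--Escott problem with a lower bound
in the spirit of \cite{BEK}.
\end{enumerate}

\section{Spaces of Hamiltonians and averaging}

\subsection{Hamiltonian structure}
In the variables \eqref{norm}, equation \eqref{beam} reads $\dot u_j=\ii\partial_{\bar u_j}H$, where
\begin{equation}\label{ham}
H=\sum_j\omega_j|u_j|^2+\frac{\varsigma}{8\pi}\int_\T\psi^4dx\,,\qquad
\psi(x)=\sum_j\frac{u_j+\bar u_{-j}}{\sqrt{2\omega_j}}\,e^{\ii jx}\,.
\end{equation}
A \emph{wave} is a pair $(k,\sigma)\in\Z\times\{\pm1\}$. Its variable is $u_k$ if $\sigma=1$ and $\bar u_{-k}$ if $\sigma=-1$.
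It lives on the mode $\sigma k$, and has \emph{momentum} $k$ and \emph{frequency} $\sigma\omega_k$.

The \emph{index} of a monomial $u^\alpha\bar u^\beta$ is $v=\alpha-\beta$, and its momentum is $\sum jv_j$. The
\emph{fold} of $v$ is the vector $v^*_0=v_0$, $v^*_j=v_j+v_{-j}$ for $j\ge1$, so that $v\cdot\omega=v^*\cdot\omega$.
For integer vectors, $|\cdot|$ is the $\ell^1$ norm. All our Hamiltonians are real and contain only
monomials of zero momentum. Their flows therefore commute with the translations in $x$, and composition with
them preserves the momentum of any function.

\subsection{An averaging lemma}
Consider variables $(\varphi,y)\in\T^{d_1}\times\R^{d_1}$ and $z\in\C^{d_2}$, with $d_1+d_2=d$ and possibly $d_1=0$. The
equations of motion are $\dot\varphi=\partial_yH$, $\dot y=-\partial_\varphi H$, $\dot z=\ii\partial_{\bar z}H$.
Fix a radius $\rho>0$ and widths $\eta_i\ge0$. For $1\le t\le4$ let $\cD_t$ be the complex domain
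$|\operatorname{Im}\varphi_i|<\eta_i+t$, $|y_i|<t\rho^2$, $|z_j|,|\bar z_j|<t\rho$. For
$F=\sum F_{\nu\lambda\alpha\beta}e^{\ii\nu\cdot\varphi}y^\lambda z^\alpha\bar z^\beta$ we use the algebra norms
\[
|F|_t:=\sum|F_{\nu\lambda\alpha\beta}|\,e^{\sum_i(\eta_i+t)|\nu_i|}(t\rho^2)^{|\lambda|}(t\rho)^{|\alpha|+|\beta|}\,.
\]
Let $\cN=\varpi\cdot y+\sum\Omega_j|z_j|^2$. The \emph{divisor} of a monomial is $\varpi\cdot\nu+\Omega\cdot(\alpha-\beta)$.

\begin{lemma}{\bf (Averaging).}\label{averaging}
Let $\Pi$ be the projection on a set of \emph{retained} monomials, stable under conjugation. Assume
that all other monomials of zero momentum have divisor of modulus at least $\gamma$. Let $r\ge1$ be an integer and
\[
|P|_4\le\epsilon\le c_*\gamma\rho^2/(dr^2)\,,\qquad|P-\Pi P|_4\le\epsilon'\le\epsilon\,,
\]
where $c_*$ is a small absolute constant. Then there is a real symplectic map $\Phi:\cD_3\to\cD_4$ such that
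$(\cN+P)\circ\Phi=\cN+Z+R$, with $Z=\Pi Z$ and
\[
|Z-\Pi P|_3\le\epsilon'\,,\qquad|R|_3\le2^{-r}\epsilon'\,,\qquad|F\circ\Phi-F|_3\le(\epsilon'/\epsilon)|F|_4\quad\text{for all }F\,.
\]
\end{lemma}

\begin{proof}
By Cauchy's estimates, $|\{F,G\}|_t\le Cd\rho^{-2}(t'-t)^{-1}(t''-t)^{-1}|F|_{t'}|G|_{t''}$ for $t<t',t''$.
Writing $L_\chi=\{\cdot,\chi\}$, it follows that
\begin{equation}\label{lie}
|L_\chi^qF|_{t-1/r}\le q!\,\big(Cdr^2\rho^{-2}|\chi|_t\big)^q|F|_t\,.
\end{equation}
Put $t_k=4-k/r$, $Z_0=\Pi P$ and $P_0=P-\Pi P$. Suppose that the Hamiltonian is $\cN+Z_k+P_k$, with $\Pi P_k=0$,
$|Z_k|_{t_k}\le2\epsilon$ and $|P_k|_{t_k}\le2^{-k}\epsilon'$. Solve $L_\chi\cN=-P_k$, so that $|\chi|_{t_k}\le2^{-k}\epsilon'/\gamma$.
The time one flow of $\chi$ maps $\cD_{t_{k+1}}$ into $\cD_{t_k}$ and gives the Hamiltonian $\cN+Z_k+P'$, where
\[
P'=(e^{L_\chi}-1)(Z_k+P_k)-\sum_{q\ge2}\frac1{q!}L_\chi^{q-1}P_k\,.
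\]
By \eqref{lie}, $|P'|_{t_{k+1}}\le2^{-k-1}\epsilon'$. Set $Z_{k+1}=Z_k+\Pi P'$ and $P_{k+1}=P'-\Pi P'$, and stop at $k=r$.
The $k$-th flow changes a function by at most $Cc_*2^{-k}\epsilon'/\epsilon$ times its norm, which gives the last estimate.
\end{proof}

\section{Small divisors and resonant configurations}

\subsection{Short resonances}
Let $\mathcal V(d,K)$ be the set of nonzero integer vectors $(v_0,\dots,v_K)$ with at most $d$ nonzero entries, all
of modulus at most $K$. Fix $d_0:=10^4+3$. We say that $\omega$ is \emph{non-resonant with exponent $A$} if, for some $\gamma>0$,
\begin{equation}\label{NR}
|v\cdot\omega|\ge\gamma K^{-A}\qquad\text{for all }K\ge2\,,\ v\in\mathcal V(d_0,K)\,.
\end{equation}

\begin{lemma}\label{lemNR}
In case $(\mathtt R)$, almost surely there is $\gamma>0$ such that $|v\cdot\omega|\ge\gamma K^{-10d}$ for all $d\ge1$, $K\ge2$ and
$v\in\mathcal V(d,K)$. In case $(\mathtt M)$ with $\tm$ of finite type, \eqref{NR} holds for some $A$.
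\end{lemma}

\begin{proof}
We have $\#\mathcal V(d,K)\le K^{4d}$, and $|\partial_{\tm_j}(v\cdot\omega)|\ge1/(4K^2)$ when $v_j\ne0$. So the first
bound fails with probability at most $C\gamma\sum_{d,K}K^{2-6d}\le C\gamma$.

In case $(\mathtt M)$ let $Q(X)$ be the product of the sums $\sum_{v_j\ne0}\pm v_j\sqrt{j^4+X}$ over all choices of signs.
It is an integer polynomial of degree at most $2^{d_0}$, with coefficients bounded by $K^C$. It is not
zero, because the square roots have distinct branch points. Thus $|Q(\tm)|\ge cK^{-C}$. Each factor of
$Q(\tm)$ is $O(K^3)$, and one of them is $v\cdot\omega$.
\end{proof}

\subsection{Configurations and trees}
From now on $L$ is a large integer, $\delta=e^{-L}$, and $o(1)$ refers to $L\to\infty$. Fix $A>0$, and set
$(x_1,\dots,x_4)=(6,3,-2,-7)$ and $(\sigma_1',\dots,\sigma'_4)=(1,1,1,-1)$.

A \emph{configuration} consists of integers $n,J,\Lambda$, of \emph{soft} waves $(k_i,\sigma_i)$, $1\le i\le n$, with distinct
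$k_i\in[J,2J]$, and of \emph{hard} waves $(p_j,\sigma'_j)$, $1\le j\le4$. We require that $n\ge100$ is even and that, with $h:=\sum k_i$,
\begin{equation}\label{config}
n,L\le J\,,\qquad nJ\ln L\le\Lambda\le L^A\,,\qquad|p_j-x_j\Lambda|\le\frac{\Lambda}{\ln L}\,,\qquad h+\sum_jp_j=0\,.
\end{equation}
For a set $U$ of these waves let $\pi(U)$ and $\tau(U)$ be the sums of their momenta and of their frequencies, and put
\[
D(U):=\omega_{\pi(U)}^2-\tau(U)^2\,.
\]

\begin{lemma}{\bf (Denominators).}\label{denominators}
Let $|U|\ge2$.

$(i)$ If $U$ has only soft waves, then $cJ^4|U|^4\le D(U)\le CJ^4|U|^4$.

$(ii)$ If $U$ consists of the $j$-th hard wave and of a soft set $S$, then $D(U)=(4+o(1))\,p_j^3\,\pi(S)$.

$(iii)$ If $U$ has two hard waves, then $c\Lambda^4\le|D(U)|\le C\Lambda^4$.

\noindent In all three cases $|D(U)|\ge cJ^4$. If $|U'|\ge2$ and $U'$ differs from $U$ by at most two soft waves, then
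\begin{equation}\label{ratio}
|D(U')|\le(1+C/|U|)\,|D(U)|\,.
\end{equation}
\end{lemma}

\begin{proof}
In case $(i)$, $\pi(U)^2-|\tau(U)|\ge(\sum k_i)^2-\sum(k_i^2+1)\ge cJ^2|U|^2$. For a soft set $S$ we have
$\pi(S)=o(\Lambda)$ and $|\tau(S)|\le3J\pi(S)$. Thus in case $(ii)$,
$D(U)=(p_j+\pi(S))^4-p_j^4+O(\Lambda^2J\pi(S))$. In case $(iii)$ the pair $\Lambda^{-2}(\pi(U)^2,|\tau(U)|)$ is within $o(1)$ of
$(81,45)$, $(16,40)$ or $(1,13)$. Finally, $D(U')-D(U)$ is $O(J^4|U|^3)$ in case $(i)$ and $O(J\Lambda^3)$ otherwise.
\end{proof}

By a \emph{tree} we mean a (non planar) tree whose leaves are the $n+4$ waves and whose other vertices have
degree $4$. It has $n/2$ internal edges, that is, edges not ending at a leaf. Its \emph{centre} is the last vertex common to the
three paths going from the fourth hard wave to the other hard waves. For an internal edge $e$, let $U_e$ be the set of waves
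which $e$ separates from the centre. It contains at most two hard waves. We define
\[
\cM:=\sum_{\rm trees}\ \prod_eD(U_e)^{-1}\,,\qquad\cW:=\sum_{\rm trees}\ \prod_e|D(U_e)|^{-1}\,.
\]
Let $\ell$ be the index of the product of the $n+4$ wave variables, and write $\mu(v):=\sum_jv_j/\omega_j$.

\begin{definition}{\bf (Resonant configurations).}\label{defres}
A configuration is \emph{resonant} if
\begin{gather}
|\mu(\ell)|\ge L^{-A}\,,\qquad\delta^4\le|\ell\cdot\omega|\le2\delta^4\,,\qquad\varsigma\,\mu(\ell)\,(\ell\cdot\omega)<0\,,\label{res1}\\
|\cM|\ge\delta\,\cW\,.\label{res2}
\end{gather}
\end{definition}

The hard waves will be chosen as follows. Suppose that $h=2e_1e_2$ with positive integers $e_1,e_2\le t$. Put
$\Lambda:=t^2+e_2^2$ and
\begin{equation}\label{quartet}
\begin{aligned}
p_1&=6\Lambda-5e_1t+e_1^2-e_1e_2\,,&\qquad p_2&=3\Lambda-e_1t-e_1e_2\,,\\
p_3&=-2\Lambda+e_1t-e_1e_2\,,& p_4&=-p_1-\Lambda\,.
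\end{aligned}
\end{equation}
Then $h+\sum p_j=0$ and $|p_j-x_j\Lambda|\le7\Lambda e_1/t$. Both $p_2^2+p_3^2$ and $p_4^2-p_1^2$ equal
$\Lambda(13\Lambda-10e_1t+2e_1^2-2e_1e_2)$. Hence $\sum\sigma_j'p_j^2=0$, and the hard waves contribute $O(\Lambda^{-2})$ to $\ell\cdot\omega$ and to $\mu(\ell)$.

Among the soft waves we shall use the \emph{triples} $\{(3y,1),(4y,1),(5y,-1)\}$, for which $\sum\sigma k^2=0$.

\subsection{The random multiplier}

\begin{proposition}\label{propR}
Let $0<\e\le1$, $A\ge10$, and let $t=t(L)$ be integers with $L^{1+4\e}\le t\le L^{A/3}$. In case $(\mathtt R)$, almost
surely, for all large $L$ there is a resonant configuration with
\[
n\le\frac{130L}{\e\ln L}\,,\qquad J\le3L^{1+3\e}\,,\qquad t^2\le\Lambda\le2t^2\,.
\]
\end{proposition}

\begin{proof}
Let $Y=\lceil L^{1+3\e}\rceil$, $J=\lceil2.6\,Y\rceil$ and $r=\lceil10L/(\e\ln L)\rceil$. For $2\le q\le Y/10$, the $q$-th \emph{atom} is
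the set of twelve waves
\[
(X-3,1),\ (X+1,1),\ (X+2,1),\ (X+3,-1),\ (X-1,-1),\ (X-2,-1)\,,\qquad X=4Y\pm7q\,.
\]
It has momentum $48Y$, satisfies $\sum\sigma k^2=0$, and contributes $O(Y^{-5})$ to $\mu$. The soft waves
will be the two triples with $y=Y\pm1$, together with $r$ atoms. Then $n=12r+6$ and $h=2(24r+12)Y$, whichever
atoms are chosen. Define the hard waves by \eqref{quartet} with $e_1=24r+12$ and $e_2=Y$. Then \eqref{config} holds.
The triples dominate $\mu(\ell)$, so $\mu(\ell)\ge cY^{-2}$.

\smallskip\noindent\emph{Choice of the atoms.}
Let $X_q$ be $Y^2$ times the total frequency of the $q$-th atom. Condition \eqref{res1} holds if the chosen $X_q$ add
up to within $\upsilon:=Y^2\delta^4/2$ of a certain number $x$. This number is bounded and is determined by the
triples and the hard waves. It is thus independent of the $X_q$, and we condition on it.

The $X_q$ are independent. Each is a sum of twelve independent terms $\pm Y^2(\omega_k-k^2)$. These have densities at least $c$
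on intervals of length at least $c$, whose midpoints add up to $O(1/Y)$. So $X_q$ has density at least $c_1$ on $[-c_1,c_1]$,
for an absolute $c_1>0$, and its law is a mixture in which the uniform law on $[-c_1,c_1]$ has weight $2c_1^2$.
Enlarge the probability space and condition on the set of atoms drawn from this uniform component. Outside an
event of probability $e^{-cY}$ there are at least $cY$ of them. With $R=\lceil L^\e\rceil$, we form from them $R$ disjoint arrays,
each made of $r$ rows of $R$ atoms.

In one array, let $\mathcal X$ count the selections of one atom per row whose sum is within $\upsilon$ of $x$. The sum of $d$
uniform variables has density at most $C/\sqrt d$. For large $d$ its density is at least $c/\sqrt d$ on any fixed bounded set.
Hence $\mathbb E\mathcal X\ge cR^r\upsilon/\sqrt r$. Given the values of one selection, a selection which differs from it in at least
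$r/2$ rows succeeds with probability at most $C\upsilon/\sqrt r$. There are at most $2^rR^{r/2}$ other selections. Since
$R^{r/2}\ge e^{5L}$ and $2^r=e^{o(L)}$, we get
\[
\mathbb E\mathcal X^2\le\big(2^rR^{r/2}+CR^r\upsilon/\sqrt r\big)\,\mathbb E\mathcal X\le C(\mathbb E\mathcal X)^2\,.
\]
So $\mathbb P(\mathcal X>0)\ge c$, and all the arrays fail with probability at most $e^{-cR}$. We take the first
successful selection in a fixed order.

\smallskip\noindent\emph{Proof of \eqref{res2}.}
Let $U_*$ consist of all soft waves and of the first hard wave, and let $j_*=\pi(U_*)=p_1+h$. The choices made so far do not
involve $\tm_{j_*}$. Since the soft momenta are positive, \eqref{config} shows that $|\pi(U_e)|=j_*$ only if $U_e=U_*$. Therefore
\[
\cM=\cM'+\cM''/D(U_*)\,,
\]
where $\cM'$, $\cM''$ and $D(U_*)-\tm_{j_*}$ do not depend on $\tm_{j_*}$. In a tree where $U_*$ occurs, every $U_e$ is
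contained in $U_*$. As $p_1>0$, Lemma \ref{denominators} shows that all the terms of $\cM''$ are positive. Since
$0<D(U_*)\le L^C$, we have $|\cM|\ge\delta^{1/2}\cM''$ outside an event of probability $L^C\delta^{1/2}$.

There are at most $C^nn!$ trees, so $\cW\le C^nn!J^{-2n}$. To bound $\cM''$ from below, join at one vertex the first hard wave,
one soft wave, and a balanced ternary tree on the other $n-1$ soft waves. Balanced means that each odd set is split
into three odd parts whose sizes differ by at most $2$. For this shape $\prod_e|U_e|\le C^n$, and there are at least
$n!/6^{n/2}$ distinct labellings. Thus $\cM''\ge c^nn!J^{-2n}$. Since $n=o(L)$, we obtain $\cM''\ge\delta^{1/2}\cW$, and \eqref{res2} follows.

The exceptional probabilities are summable in $L$, and the Borel--Cantelli lemma concludes the proof.
\end{proof}

\subsection{The constant mass}
In case $(\mathtt M)$ we use the functions, holomorphic for $|y|\ge2$,
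\[
\phi(y):=y^2\big(\sqrt{1+\tm y^{-4}}-1\big)=\frac{\tm}{2y^2}+O(y^{-6})\,,\qquad
\chi(y):=\frac1{y^2+\phi(y)}-\frac{2\phi(y)}\tm=-\frac{\tm}{4y^6}+O(y^{-10})\,.
\]
If $\sum\sigma k^2=0$, the sum being over all the waves, then
\begin{equation}\label{phichi}
\ell\cdot\omega=\sum\sigma\phi(k)\,,\qquad\mu(\ell)=\frac2\tm\,\ell\cdot\omega+\sum\sigma\chi(k)\,.
\end{equation}

\begin{proposition}\label{propM}
Let $A\ge200$ and let $t$ be an integer with $L^{30}\le t\le L^{A/3}$. In case $(\mathtt M)$, for every $\tm\in[1,2]$ and all large $L$,
there is a resonant configuration with $n\le CL^3$, $J=L^{24}$ and $t^2\le\Lambda\le2t^2$.
\end{proposition}

\begin{proof}
\emph{Choice of the waves.} Apply Lemma \ref{digit} with $\td=\td_0+i/2$, for $i=0,1,\dots,10L$. For each $i$ we obtain a block
of waves $(X+Qq,\epsilon_q)$, where $q$ runs over the indices with $\epsilon_q\neq0$. The blocks can be taken with distinct momenta.
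Indeed at most $CL^3$ momenta have been used at any stage. We choose $X$ not among them, and then at most $CL^5$ of the $L^6$ available
values of $Q$ are forbidden. Each block has even cardinality and satisfies $\sum\sigma k^2=0$. The $i$-th block has
\[
\Big|\sum\sigma\phi(k)\Big|=:b_i=(1+o(1))J^{-2}e^{-\td_0-i/2}\,.
\]
We remain free to reverse all the signs in any block. Whatever we do, the blocks contribute at most $CJ^{-6}$ in total to $|\sum\sigma\chi(k)|$.

Let $Y=\lfloor J/29\rfloor$ and let $R$ be a large even constant. Add the triples with $10Y<y\le10Y+100R$ and, with reversed signs,
the triples with $11Y<y\le11Y+121R$. Their momenta are distinct and lie in $[J,2J]$, and we reserve them before choosing the blocks.
For these triples the leading terms of $\sum\sigma k^{-2}$ cancel, so $\sum\sigma\phi(k)=O(J^{-3})$. On the other hand
\[
\sum\sigma k^{-6}=(1+o(1))(3^{-6}+4^{-6}-5^{-6})(10^{-4}-11^{-4})\,R\,Y^{-6}\,.
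\]
Now $n$ is even, and so is $h$, because $\sum\sigma k^2=0$. Define the hard waves by \eqref{quartet} with $e_1=1$ and
$e_2=h/2\le CL^{27}$. Then \eqref{config} holds. If $R$ is large, the sum $\sum\sigma\chi(k)$ over all the waves is at most $-J^{-6}$.

We have $b_i\le2b_{i+1}$, and $|x|\le2b_i$ implies $\big||x|-b_i\big|\le b_i$. Choosing the signs of the blocks one after the other, we
can therefore approximate any $x$ with $|x|\le2b_0$ by $\sum\pm b_i$, with an error at most $b_{10L}\le\delta^5$. In this way we arrange that
$|\ell\cdot\omega-\frac32\varsigma\delta^4|\le\delta^5$. By \eqref{phichi}, $\mu(\ell)\le-J^{-6}/2$, and \eqref{res1} holds.

\smallskip\noindent\emph{Proof of \eqref{res2}.} For a soft set $S$ let $G(S)\ge0$ be the sum of $\prod D^{-1}$ over the rooted ternary trees
with leaves $S$, the root edge included, with $G(S)=1$ if $|S|=1$. Let $G^{*q}(S)$ be the sum of $G(S_1)\cdots G(S_q)$ over the ordered partitions of $S$.
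Then $G^{*3}(S)=6D(S)G(S)$ for $|S|\ge3$. Hence $G^{*3}\le Ch^4G$, and $G^{*2r}\le(Ch^4)^{r-1}G^{*2}$. Let $V>0$ be the value of $G^{*2}$
on the set of all soft waves.

The \emph{skeleton} of a tree is the subtree spanned by the hard waves. If it has $r$ internal edges, then $2r$ soft
subtrees are attached to it. In particular $r\ge1$. There are at most $C^r$ such skeletons, and $|D|\ge c\Lambda^3$ on their internal edges. So the trees
with $r\ge2$ contribute at most $Ch^4\Lambda^{-6}V$ to $\cW$. Let now $r=1$. If the internal edge has two hard waves on each side,
the contribution to $\cW$ is $O(\Lambda^{-4}V)$. Otherwise it separates one hard wave, together with all the soft ones, from the centre. Since $h^2\le\Lambda$,
Lemma \ref{denominators}-$(ii)$ gives
\[
\cM=\frac{V}{8h\Lambda^3}\Big(\frac1{6^3}+\frac1{3^3}-\frac1{2^3}-\frac1{7^3}+o(1)\Big)\,,\qquad\cW\le\frac{CV}{h\Lambda^3}\,.
\]
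Hence $|\cM|\ge c\cW$.
\end{proof}

\section{A resonant normal form}\label{secNF}

The upper bounds in Theorems \ref{thmR} and \ref{thmM} both follow from the next statement. Its proof occupies
Sections \ref{secNF}, \ref{secK} and \ref{secdyn}.

\begin{theorem}{\bf (From a resonant configuration to instability).}\label{thmD}
Given $s>0$, $0<\theta\le1$ and $A$, there is $C_0$ with the following property. Assume \eqref{NR}, let $L$ be large, and
suppose that there is a resonant configuration with
\begin{equation}\label{Lambda}
\Lambda^\theta\ge C_0\,n\,(n\ln L+L+J^\theta)\,.
\end{equation}
Then there is a trigonometric polynomial $u(0)$ with $\|u(0)\|_s\le e^{-L}$, such that $\|u(t)\|_{s_*}\ge e^L$ for some
$0<t\le\exp(13s\Lambda^\theta)$.
\end{theorem}

\noindent\textbf{Setting of parameters.} We put
\begin{equation}\label{param}
N:=\Lambda^2\,,\qquad a:=\exp\big(-C_1(n\ln L+L+J^\theta)\big)\,.
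\end{equation}
The constants $C,c$ depend only on $s,\theta,A$. We take $C_1$ large with respect to them, then $C_0$ large, and finally $L$ large.
Thus $aL^{Cn}\le\delta^{10}$, $a^{-n}\le e^{\Lambda^\theta}$ and $\ln(1/a)=o(LJ)$. A quantity is \emph{negligible} if it is
$O(\exp(-c\Lambda^\theta\ln L))$. It remains negligible after multiplication by a fixed power of $e^{\Lambda^\theta}$.

Let $H_N$ be the restriction of $H$ to the modes $|j|\le N$. The mode $0$ and the modes of the $n+4$ waves are called
\emph{interior}, and the other modes with $|j|\le N$ are \emph{exterior}. An index $v$ is \emph{admissible} if it has zero momentum and
$\sum_{j\ {\rm exterior}}|v_j|\le2$.

\begin{lemma}\label{short}
If $v\ne0$ is admissible, has at most $d_0$ nonzero entries, and $|v|\le N^2$, then $|v\cdot\omega|\ge L^{-C}$.
\end{lemma}

\begin{proof}
By \eqref{NR} it suffices to show that $v^*\ne0$. If $v^*=0$, then $v_{-j}=-v_j$ and $\sum_{j>0}jv_j=0$. For $j>0$ at least one of
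$\pm j$ is exterior, so $\sum_{j>0}|v_j|\le2$. These facts force $v=0$.
\end{proof}

\subsection{The Birkhoff step}
Apply Lemma \ref{averaging} to $H_N$, without angles, with $r=N$ and with $\gamma=L^{-C}$ given by Lemma \ref{short}. Retain the monomials whose divisor
is smaller than $\gamma$ in modulus. The quartic term has norm at most $(CN\rho)^4$, so the hypotheses hold for a radius $\rho=L^{-C}\le N^{-2}$,
which is fixed from now on. We obtain $\Phi_1=\mathrm{id}+O(u^3)$ such that, up to a negligible term,
\begin{equation}\label{BNF}
H_N\circ\Phi_1=\cH(I)+Z'\,,\qquad I_j=|u_j|^2\,,
\end{equation}
where $Z'$ collects the monomials with nonzero index. Both $Z'$ and $\cH-\omega\cdot I$ have norm at most $1$. By Lemma \ref{short}, each
monomial of $Z'$ satisfies one of the following:
\begin{equation}\label{abc}
\begin{aligned}
&\text{(a) it has degree at least $3$ in the exterior modes;}\\
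&\text{(b) it has degree at least $10^4$ in the nonzero interior modes;}\\
&\text{(c) it has degree larger than $N$ in the mode $0$.}
\end{aligned}
\end{equation}
The part of $\cH$ quadratic in $I$ is the average over all phases of the quartic term in \eqref{ham}, namely
$\frac{3\varsigma}8\big[2(\sum I_j/\omega_j)^2-\sum I_j^2/\omega_j^2\big]$. By Cauchy's estimates, for $\max|I_j|\le\delta^3$ and $|v|\le N^2$,
\begin{equation}\label{twist}
\partial_{I_j}\big(v\cdot\nabla\cH\big)=\frac{3\varsigma}{4\omega_j}\Big(2\mu(v)-\frac{v_j}{\omega_j}\Big)+O(L^C\delta^3)\,.
\end{equation}

\subsection{Choice of the actions}
Let $\xi$ be the vector of actions equal to $\xi_0$ on the mode $0$, to $\xi_i$ on the mode $\sigma_ik_i$, and to zero elsewhere.

\begin{lemma}{\bf (A single resonance).}\label{actions}
There are $\xi_1,\dots,\xi_n\in[a^2,2a^2]$ and $\xi_0\in[c\delta^4,L^C\delta^4]$ such that $\ell\cdot\nabla\cH(\xi)=0$, and
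$|v\cdot\nabla\cH(\xi)|\ge a^3$ for every admissible $v\notin\Z\ell$ with $|v|\le N$.
\end{lemma}

\begin{proof}
Let $\xi'=(\xi_1,\dots,\xi_n)\in[a^2,2a^2]^n$. At $\xi_0=0$ the function $\ell\cdot\nabla\cH$ equals $(1+o(1))\,\ell\cdot\omega$. By \eqref{twist}, its
derivative in $\xi_0\in[0,\delta^3]$ is $(1+o(1))\,3\varsigma\mu(\ell)/(2\omega_0)$. By \eqref{res1} and $|\mu(\ell)|\le1$, it has a unique zero
$\xi_0(\xi')$, which is smooth in $\xi'$ and lies in the stated range.

Fix $v$, and let $f(\xi')$ be the value of $v\cdot\nabla\cH$ at $(\xi_0(\xi'),\xi')$. Put $\nu_i=\sigma_iv_{\sigma_ik_i}$ and
$\lambda=(2\mu(v)-v_0/\omega_0)/(2\mu(\ell))$. Implicit differentiation and \eqref{twist} give
\[
\partial_{\xi_i}f=\frac{3\varsigma\sigma_i}{4\omega_0\omega_{k_i}^2}\,\gamma_i+O(L^C\delta^3)\,,\qquad
\gamma_i:=v_0\sigma_i\omega_{k_i}-(\nu_i-\lambda)\omega_0\,.
\]
The difference $\gamma_i-\gamma_l$ is an integer combination of $\omega_0,\omega_{k_i},\omega_{k_l}$. It is nontrivial for some $i\ne l$, unless $v_0=0$ and
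$\nu_1=\dots=\nu_n$. If it is nontrivial, \eqref{NR} shows that one partial derivative of $f$ has modulus at least $L^{-C}$ on the whole cube.
Then $|f|<a^3$ on a proportion at most $L^Ca$ of the cube. There are at most $L^{Cn}$ indices $v$, so these sets do not cover the cube.

In the remaining case $v'=v-\nu_1\ell$ is admissible, nonzero, and has at most six nonzero entries. Then
$f=v'\cdot\nabla\cH=v'\cdot\omega+O(\delta^3)$, and $|f|\ge L^{-C}$ by Lemma \ref{short}.
\end{proof}

\subsection{Normal form around the torus}
With $\xi$ as in Lemma \ref{actions}, we write $u_0=\sqrt{\xi_0+y_0}\,e^{\ii\varphi_0}$, and we write the variable of the $i$-th soft wave as
$\sqrt{\xi_i+\sigma_iy_i}\,e^{\ii\varphi_i}$. This change of variables is symplectic, and monomials keep their index and their momentum.
We call $w_1,\dots,w_4$ the variables of the hard waves, so that $\bar w_4=u_{-p_4}$, and we call $z$ the exterior variables. From now on
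$\cD_t$ and $|\cdot|_t$ refer to the variables $(\varphi,y,w,z)$, with
\[
\text{radius }a^4\,,\qquad\eta_0=L\,,\qquad\eta_1=\dots=\eta_n=0.99\ln(1/a)\,.
\]
The resonant monomial is $W:=e^{\ii(\varphi_1+\dots+\varphi_n)}w_1w_2w_3w_4$. We now write $I=(|w_1|^2,\dots,|w_4|^2)$.

\begin{proposition}{\bf (Resonant normal form).}\label{RNF}
There is a real symplectic map $\Phi_2:\cD_2\to\cD_4$, commuting with translations, such that
\begin{equation}\label{close}
|F\circ\Phi_2-F|_2\le a^{50}|F|_4\qquad\text{for all }F\,,
\end{equation}
and such that the following holds for $\Phi:=\Phi_1\circ\Phi_2$. Up to a constant and a negligible term, $H_N\circ\Phi=\cK+\cQ$, with $|\cK|_2,|\cQ|_2\le1$.
The monomials of $\cQ$ have degree at least $3$ in $z,\bar z$, and those of $\cK$ have index in $\Z\ell$. On $\{z=0\}$,
\begin{equation}\label{K}
\cK=g(y,I)+\kappa W+\bar\kappa\bar W+\cK'\,,
\end{equation}
where $\kappa\in\C$, and each monomial of $\cK'$ is a multiple of $W$ or $\bar W$ by a non-constant monomial in $y,I,W,\bar W$. The \emph{detuning}
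$\cE:=\sum_{i\ge1}\partial_{y_i}g+\sum_j\sigma'_j\partial_{I_j}g$ satisfies
\begin{equation}\label{detuning}
\cE(0,0)=0\,,\qquad|\partial_{y_0}\cE|\ge L^{-C}\,,\quad|\nabla\cE|\le L^C\qquad\text{for }|y_i|,|I_j|\le a^8\,.
\end{equation}
The numbers $\varpi_i:=\partial_{y_i}g(0,0)$ and $\Omega_j:=\sigma_j'\partial_{I_j}g(0,0)$ differ by $O(\delta^3)$ from the corresponding linear
frequencies $\omega_0$, $\sigma_i\omega_{k_i}$, $\sigma'_j\omega_{p_j}$.
\end{proposition}

\begin{proof}
Let $\cN$ be the linear part of $\cH$ at $\xi$, and write \eqref{BNF} as $\cH(\xi)+\cN+P$. In the norm $|\cdot|_4$, the variable $u_0$ is $O(L^C\delta)$,
the soft variables are $O(a^{1/100})$, and the other variables are $O(a^4)$. All are much smaller than $\rho$. So the Taylor remainder of $\cH$
is $O(L^Ca^{16})$, and the monomials of type (a) in \eqref{abc} contribute $O(L^Ca^{12})$. Those of type (b) or (c) contribute at most $a^{80}$.

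We retain the monomials with index in $\Z\ell$, those of degree at least $3$ in $z,\bar z$, and those whose index has norm larger than $N$.
By Lemma \ref{actions}, we can apply Lemma \ref{averaging} with $\gamma=a^3$, $\epsilon=L^Ca^{12}$, $\epsilon'=a^{80}$ and $r=N$. The remainder and the
retained monomials of the third kind are negligible on $\cD_{5/2}$. This gives the stated form of the Hamiltonian.

Up to a constant, $g$ differs from the restriction of $\cH$ to $\{z=0\}$ by at most $a^{80}$. Hence $\cE-\ell\cdot\nabla\cH=O(a^{71})$, and the
derivatives of this difference are $O(a^{63})$. By \eqref{twist} and \eqref{res1}, we get the two inequalities in \eqref{detuning}, and a real zero
$y_0=O(a^{70})$ of $y_0\mapsto\cE((y_0,0),0)$. We move this zero to the origin by a translation of $y_0$, which we include in $\Phi_2$.
Estimate \eqref{close} follows from Lemma \ref{averaging} and Cauchy's estimates.
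\end{proof}

\section{The coupling coefficient}\label{secK}

\begin{proposition}{\bf (Lower bound on the coupling).}\label{coupling}
We have $|\kappa|\ge a^{n+1}$.
\end{proposition}

We do not follow $\kappa$ through the Lie series. We recover it from the PDE satisfied by the normalizing map.

\subsection{A formula for $\kappa$}
Let $\Psi$ be the function $\psi(0)\circ\Phi$, restricted to $\{z=0\}$. The $j$-th Fourier coefficient of $\psi\circ\Phi$ is the sum of the
monomials of $\Psi$ with momentum $j$. For $B\subset\{1,2,3,4\}$, let
\[
F^B(\varphi)=\sum_\nu F^B_\nu e^{\ii\nu\cdot\varphi}\,,\qquad\nu=(\nu_0,\nu')\in\Z\times\Z^n\,,
\]
be the coefficient of $\prod_{j\in B}w_j$ in the Taylor expansion of $\Psi$ in $(y,w,\bar w)$. We define $(\Psi^3)^B_\nu$ in the same way, and set
\[
\pi(\nu,B)=\sum_{i\ge1}\nu_ik_i+\sum_{j\in B}p_j\,,\qquad\tau(\nu,B)=\nu\cdot\varpi+\sum_{j\in B}\Omega_j\,,\qquad
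\widehat D(\nu,B)=\omega_{\pi(\nu,B)}^2-\tau(\nu,B)^2\,.
\]
Let $\mathbf 1=(0,1,\dots,1)$, and let $\Gamma$ be the Fourier coefficient at $\nu=\mathbf 1$ of
\begin{equation}\label{Gamma}
F^4\big(F^1F^2F^3+F^\emptyset F^{12}F^3+F^\emptyset F^{13}F^2+F^\emptyset F^{23}F^1\big)\,.
\end{equation}

\begin{lemma}\label{formula}
Up to negligible errors, measured in $|\cdot|_1$ in the first line,
\begin{gather}
\widehat D(\nu,B)F^B_\nu=-\varsigma(\Psi^3)^B_\nu\qquad\text{for }|B|\le2\,,\label{eqF}\\
\kappa\sum_\nu\tau(\nu,4)|F^4_\nu|^2=-3\varsigma\,\Gamma\,.\label{eqkappa}
\end{gather}
\end{lemma}

\begin{proof}
The vector field of $\cK+\cQ$ is tangent to $\{z=0\}$. Let $X$ be its restriction, seen as a derivation. Up to negligible errors, the equations of $H_N$ give
\begin{equation}\label{PDE}
X^2\Psi+\omega^2\Psi+\varsigma\Psi^3=0\,,
\end{equation}
where $\omega^2$ multiplies the monomials of momentum $j$ by $\omega_j^2$. We use \eqref{PDE} only up to degree $3$ in $w$. There the cut-off $|j|\le N$
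produces a negligible error, because it affects only harmonics with $|\nu'|\ge N/(3J)$.

Let $\cL$ be the vector field of the linear part of $g$. It multiplies $e^{\ii\nu\cdot\varphi}$, $w_j$, $\bar w_j$ by $\ii\nu\cdot\varpi$, $\ii\Omega_j$, $-\ii\Omega_j$.
By \eqref{K}, on $\{y=0\}$ the field $X-\cL$ vanishes to second order in $(w,\bar w)$. On $\{y=\bar w=0\}$ we have
\[
X=\cL-\ii\kappa\sum_j\sigma_j'\,\frac W{w_j}\,\partial_{\bar w_j}+O(w^4)\,.
\]
The terms of degree at most $2$ in \eqref{PDE} now give \eqref{eqF}.

Consider the coefficient of $w_1w_2w_3$. By reality, the coefficient of $\bar w_4$ in $\Psi$ is $\overline{F^4}$. Since $\cE(0,0)=0$, the functions $W/w_4$ and
$\bar w_4$ have the same eigenvalue for $\cL$. So the two cross terms in $X^2\Psi$ are equal, and we find
\[
\widehat DF^{123}+2\kappa\,e^{\ii\mathbf 1\cdot\varphi}\sum_\nu\tau(\nu,4)\overline{F^4_\nu}\,e^{-\ii\nu\cdot\varphi}
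+3\varsigma(F^\emptyset)^2F^{123}+6\varsigma\big(F^1F^2F^3+F^\emptyset F^{12}F^3+\cdots\big)=0\,,
\]
with the same bracket as in \eqref{Gamma}. Multiply by $F^4$ and take the Fourier coefficient at $\mathbf 1$. We have
$\widehat D(\nu,123)=\widehat D(\mathbf 1-\nu,4)$, and $\widehat DF^4=-3\varsigma(F^\emptyset)^2F^4$ by \eqref{eqF}. Hence the terms containing $F^{123}$ cancel, and
\eqref{eqkappa} remains.
\end{proof}

\subsection{A one-sided estimate}
Write $\Psi=\Psi_1+\Psi_2$, where $\Psi_1$ is $\psi(0)\circ\Phi_1$ in the variables $(\varphi,y,w)$, and split $F^B$ accordingly. The power series
$\psi(0)\circ\Phi_1$ has majorant $O(N\rho)=o(1)$ on the polydisc of radius $\rho$. Together with \eqref{close}, this gives
\begin{equation}\label{apriori}
\sum|F^B_{1,\nu}|\,\rho^{|B|}e^{L|\nu_0|}\Big(\frac\rho{2a}\Big)^{|\nu'|}=o(1)\,,\qquad
\sum|F^B_{2,\nu}|\,e^{L|\nu_0|}a^{-0.99|\nu'|}\le a^{40}\,.
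\end{equation}
Here and below the sums run over all $\nu$ and over $|B|\le2$. In particular the sum in \eqref{eqkappa} is $O(L^C)$.

The second bound is too weak at $\nu=\mathbf 1$, where the main term has size $a^n$. We improve it by using the positivity of the soft momenta.
Let $|\nu|_+:=\sum_{i\ge1}\max\{\nu_i,0\}$ and
\[
\mathcal S(\lambda):=\sum|F^B_\nu|\,\rho^{|B|}\,e^{L|\nu_0|/2}\,\lambda^{\min\{|\nu|_+,\,n+1\}}\,,\qquad1\le\lambda\le\rho/(2a)\,.
\]

\begin{lemma}\label{onesided}
We have $\mathcal S(\rho/(2a))=o(1)$.
\end{lemma}

\begin{proof}
Call $\nu$ \emph{good} if $100\le|\nu'|\le2n+2$, $|\nu|_+\ge0.99|\nu'|$ and $|\nu_0|\le J^2|\nu'|$. If any of these conditions fails, then
\[
a^{-\min\{|\nu|_+,n+1\}}\le a^{-1}e^{L|\nu_0|/2}a^{-0.99|\nu'|}\,.
\]
By \eqref{apriori}, such $\nu$ contribute $o(1)$ to $\mathcal S(\lambda)$.

For good $\nu$ we have $0.97J|\nu'|\le\pi(\nu,\emptyset)=o(\Lambda)$ and $|\tau(\nu,\emptyset)|\le7J^2|\nu'|$. In particular
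$\pi(\nu,\emptyset)^2\ge10|\tau(\nu,\emptyset)|$. The three computations in the proof of Lemma \ref{denominators} then give $|\widehat D(\nu,B)|\ge1$ for $|B|\le2$.
The weight defining $\mathcal S$ is submultiplicative, so \eqref{eqF} yields $\mathcal S(\lambda)\le o(1)+\mathcal S(\lambda)^3$, uniformly in $\lambda$.
Since $\mathcal S$ is continuous and $\mathcal S(1)=o(1)$, the lemma follows.
\end{proof}

\subsection{Proof of Proposition \ref{coupling}}
Let $U$ be a set of waves with soft part $S$ and hard part $B$, where $|B|\le2$. For $|q|\le J$ let $f_{q,U}$ and $\widehat D(q,U)$ be the values of
$F^B_\nu$ and $\widehat D(\nu,B)$ at $\nu=(q,1_S)$, where $1_S$ is the indicator of $S$. On such families we use the norm
\[
\|f\|:=\sum_{q,U}|f_{q,U}|\,\rho^{|B|}(\rho/2a)^{|S|}\,.
\]
By Lemma \ref{onesided}, $\|f\|=o(1)$. By Lemma \ref{denominators}, for $|U|\ge2$,
\begin{equation}\label{DD}
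\widehat D(q,U)=D(U)\big(1+O\big((|q|+n\delta^3)J^{-2}\big)\big)\,.
\end{equation}
For a single wave $U$ let $\mathtt c_U$ be $(\xi_i/2\omega_{k_i})^{1/2}$ if it is soft, and $(2\omega_{p_j})^{-1/2}$ if it is hard. From
$\Phi_1=\mathrm{id}+O(u^3)$ and \eqref{apriori} we get
\begin{equation}\label{leaves}
\sum_q|f_{q,\emptyset}|\le L^C\delta^2\,,\qquad|f_{0,U}-\mathtt c_U|+\sum_{q\ne0}|f_{q,U}|\le L^C\delta^2\,\mathtt c_U\quad\text{for }|U|=1\,.
\end{equation}

\noindent\emph{A closed system.} Expand the right hand side of \eqref{eqF} at $\nu=(q,1_S)$ as a convolution. If one of the three harmonics has a negative
soft entry, then their norms $|\cdot|_+$ add up to at least $|S|+1$. By Lemma \ref{onesided}, these terms have total norm at most $2a/\rho$. The terms in which
some harmonic has $|\nu_0|>J$ have total norm at most $e^{-LJ/2}\le a$. Hence, for $|U|\ge2$,
\begin{equation}\label{recursion}
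f_{q,U}=\frac{-\varsigma}{\widehat D(q,U)}\sum_{\substack{U_1\sqcup U_2\sqcup U_3=U\\ q_1+q_2+q_3=q}}f_{q_1,U_1}f_{q_2,U_2}f_{q_3,U_3}\,,
\end{equation}
up to an error of norm $L^Ca$. Keep fixed the entries with $|U|\le1$. Then the right hand side of \eqref{recursion} is a contraction on the ball $\|f\|\le1/4$.
Its fixed point $\tilde f$ satisfies $\|f-\tilde f\|\le L^Ca$. The same estimates apply to the product \eqref{Gamma}. So we may compute $\Gamma$ from $\tilde f$, with an
error at most $L^Ca(2a/\rho)^n\le L^{Cn}a^{n+1}$.

\smallskip\noindent\emph{Expansion in trees.} Iterating \eqref{recursion} in each factor of \eqref{Gamma} gives a sum over trees, whose centre is the product
\eqref{Gamma}. Besides the $n+4$ waves, a tree may have $d\ge0$ \emph{idle} leaves, which stand for the factors $f_{q,\emptyset}$. It then has
$(n+d)/2$ internal edges. Let $\mathtt c\ge a^nL^{-Cn}$ be the product of the $n+4$ numbers $\mathtt c_U$.

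A tree with $d=0$ occurs $6^{n/2}$ times, because the three factors in \eqref{recursion} are ordered. By \eqref{DD}, \eqref{leaves} and $n\le J$, these trees contribute
\[
\mathtt c\,(-6\varsigma)^{n/2}\big(\cM+O(L^C\delta^2)\,\cW\big)\,.
\]
The trees with $d\ge1$ idle leaves contribute at most $\mathtt c\,6^{n/2}(L^C\delta^2)^d\,\cW_d$, where $\cW_d$ is the sum of
$\prod_e|D(U_e)|^{-1}$ over these trees. By Lemma \ref{idle}, $\cW_d\le L^{Cd}\cW$. Altogether,
\[
|\Gamma|\ge\mathtt c\,6^{n/2}\big(|\cM|-L^C\delta^2\cW\big)-L^{Cn}a^{n+1}\,.
\]
Now $\cW\ge L^{-Cn}$, and $|\cM|\ge\delta\cW$ by \eqref{res2}. By the choice of $a$ we obtain $|\Gamma|\ge\delta L^{-Cn}a^n$. Then \eqref{eqkappa} gives
$|\kappa|\ge a^{n+1}$. \qed

\section{Times of stability and instability}

\subsection{The unstable solution and proof of Theorem \ref{thmD}}\label{secdyn}
Put
\[
\beta:=a^{n+1}\le|\kappa|\,,\qquad\zeta:=e^{-s(6.2\Lambda)^\theta}\,,\qquad b:=\zeta/\beta\,,\qquad t_*:=\frac{\pi}{2|\kappa|b^2}\le\zeta^{-2}\le e^{13s\Lambda^\theta}\,.
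\]
If $C_0$ is large, \eqref{Lambda} gives
\begin{equation}\label{bsmall}
b\,e^{s(6.1\Lambda)^\theta}\le\beta^3\,.
\end{equation}
Let $u(0)$ be the image under $\Phi$ of the real point
\[
\varphi=0\,,\qquad y=(y_0,0,\dots,0)\,,\qquad w=(\zeta,b,b,0)\,,\qquad z=0\,,
\]
where $y_0=O(L^Cb^2)$ is chosen, by \eqref{detuning}, so that $\cE=0$ at this point. We set $u_j(0)=0$ for $|j|>N$.

\smallskip\noindent\emph{Size of the datum.} We have $|u_0(0)|\le L^C\delta^2$. The function $u_j\circ\Phi$ has $|\cdot|_2$ norm at most $1$, and all its
monomials have momentum $j$. Consider one of them which does not vanish at the initial point. By subadditivity, $e^{s|j|^\theta}$ is at most
$e^{s(2J)^\theta|\nu'|}$ times one factor $e^{s(6.1\Lambda)^\theta}$ for each $w_i$ or $\bar w_i$ in the monomial. Compare with the weights of $|\cdot|_2$. Each unit of $|\nu'|$ leaves
a factor $a^{0.99}e^{s(2J)^\theta}\le a^{1/2}$. By \eqref{bsmall}, each $w_i$ or $\bar w_i$ leaves a factor at most $\beta^3a^{-4}\le a^{1/2}$.
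If $j\ne0$, at least one such factor is present. Hence $e^{s|j|^\theta}|u_j(0)|\le a^{1/2}$, and $\|u(0)\|_s\le\delta$.

\smallskip\noindent\emph{Reduction to the normal form.} Suppose by contradiction that $\|u(t)\|_{s_*}<e^L$ on $[0,t_*]$. Then the modes $|j|>N$ are negligible,
and the modes $|j|\le N$ solve the equations of $H_N$ with a negligible forcing. The map $\Phi$ is symplectic and its differential is $O(a^{-C})$ on $\cD_1$, so the inverse of the
differential is also $O(a^{-C})$. We can thus lift the solution through $\Phi$. As long as the lift stays in $\cD_1$, it solves the equations of $\cK+\cQ$ with a negligible forcing.

Since $\cK$ commutes with $|z|^2$, we have $\frac d{dt}|z|\le a^{-C}|z|^2$ up to a negligible term. So $z$ stays negligible. The functions
\[
y_0\,,\qquad y_i+|w_4|^2\quad(1\le i\le n)\,,\qquad|w_j|^2+|w_4|^2\quad(1\le j\le3)
\]
also commute with $\cK$, and therefore change by negligible amounts. Thus $|w_1|,|w_4|\le2\zeta$, and all $y_i$ and $I_j$ stay within $2\zeta^2$ of their initial
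values. In particular the lift exists up to time $t_*$, and $|\cE|\le L^C\zeta^2$ along it.

\smallskip\noindent\emph{The transfer.} Let $\vartheta_j(t)=\int_0^t\partial_{I_j}g$ and
\[
V_1=e^{-\ii\vartheta_1}w_1\,,\qquad V_4=e^{-\ii\vartheta_4}\bar w_4\,,\qquad E=e^{\ii(\vartheta_1-\vartheta_4)}e^{\ii(\varphi_1+\dots+\varphi_n)}w_2w_3\,.
\]
By \eqref{K} and Cauchy's estimates,
\[
\dot V_1=\ii\bar\kappa\bar EV_4+O(a^{-25}b^4\zeta)\,,\qquad\dot V_4=\ii\kappa EV_1+O(a^{-25}b^4\zeta)\,,\qquad
\dot E=\ii\cE E+O(a^{-25}b^2\zeta^2)\,.
\]
We have $\zeta^2t_*\le2\beta$ and $b^4t_*\le2\beta^5$, while $a^{-25}\beta=o(1)$. Hence $E=(1+o(1))b^2$ on $[0,t_*]$. In the time $|\kappa|b^2t\in[0,\pi/2]$, the
pair $(V_1,V_4)$ therefore solves
\[
V_1'=\ii\frac{\bar\kappa}{|\kappa|}V_4+o(\zeta)\,,\qquad V_4'=\ii\frac{\kappa}{|\kappa|}V_1+o(\zeta)\,,\qquad(V_1,V_4)(0)=(\zeta,0)\,.
\]
It follows that $|w_4(t_*)|=(1+o(1))\zeta$.

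\smallskip\noindent\emph{Back to the original variables.} Let $j=-p_4$. We evaluate $u_j\circ\Phi$ at time $t_*$, ignoring the negligible $z$. The monomials which are linear
in $\bar w_4$, and contain no other hard variable, give $(1+o(1))\bar w_4$. This follows from $\Phi_1=\mathrm{id}+O(u^3)$ and \eqref{close}. The monomials of degree at least $2$ in $(w,\bar w)$
give $O(a^{-8}b^2)=o(\zeta)$. In each remaining monomial the momentum of the hard factor, if any, differs from $j$ by at least $\Lambda/2$. Hence $|\nu'|\ge\Lambda/(4J)$, and these
monomials give at most
\[
a^{\Lambda/(5J)}\le\exp(-C_1\Lambda J^{\theta-1}/5)\le\exp(-C_1\Lambda^\theta/5)=o(\zeta)\,.
\]
So $|u_j(t_*)|\ge\zeta/2$. Since $s_*j^\theta\ge s(6.5\Lambda)^\theta$, we get
\[
\|u(t_*)\|_{s_*}\ge\tfrac12\exp\big(s(6.5^\theta-6.2^\theta)\Lambda^\theta\big)>e^L\,.
\]
This contradiction proves Theorem \ref{thmD}. \qed

\subsection{Proof of Theorem \ref{thmM} and of the upper bounds in Theorem \ref{thmR}}
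Given a small $\delta$, it suffices to treat $e^{-L}$, where $L=\lceil\ln(1/\delta)\rceil$. Fix $A\ge200/\theta$ such that \eqref{NR} holds. By Lemma \ref{lemNR}
this is possible, and in case $(\mathtt R)$ the number $A$ is deterministic. Let $C_0$ be given by Theorem \ref{thmD}.

In case $(\mathtt M)$ use Proposition \ref{propM} with $t=\lceil L^{30/\theta}\rceil$. The right hand side of \eqref{Lambda} is $O(L^{27})$, and
$L^{60}\le\Lambda^\theta\le CL^{60}$. Theorem \ref{thmM} follows.

In case $(\mathtt R)$ with $\theta<1$, choose $0<\e\le1$ with $(1+5\e)\theta\le1$. For the configurations of Proposition \ref{propR} we have $J^\theta\le3L$. So the right hand side
of \eqref{Lambda} is at most $C_2L^2/\ln L$, where $C_2$ depends only on $s,\theta$. Take $t=\lceil(C_2L^2/\ln L)^{1/(2\theta)}\rceil$, which is at least $L^{1+4\e}$ for large $L$. Then
\eqref{Lambda} holds and $\Lambda^\theta\le CL^2/\ln L$. This proves \eqref{growth}, and hence the upper bound in \eqref{twosided}.

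If $\theta=1$, take $t=\lceil L^{1+4\e}\rceil$. The right hand side of \eqref{Lambda} is $O(L^{2+3\e})$, and $\Lambda$ is of order $L^{2+8\e}$. Since $\e$ is arbitrary, the last
assertion of Theorem \ref{thmR} follows. \qed

\subsection{Proof of the lower bound in Theorem \ref{thmR}}
We use the norms
\[
|F|_{\rho,s}=\rho^{-1}\sup_{\|u\|_s\le\rho}\|X_{\underline F}(u)\|_s
\]
of \cite{BMP,FM}, where $X_{\underline F}$ is the Hamiltonian vector field of the majorant series of $F$. We need two facts from
\cite[Proposition 2.1, Lemmata 2.1 and 3.1]{BMP}.
\begin{enumerate}[(1)]
\item For $\rho'\le\rho$ one has $|\{F,G\}|_{\rho,s}\le4(1+\rho/\rho')|F|_{\rho+\rho',s}|G|_{\rho+\rho',s}$. If $|G|_{\rho+\rho',s}\le\rho'/(8e(\rho+\rho'))$, the time one
flow of $G$ is analytic and maps the ball of radius $\rho$ into the ball of radius $\rho+\rho'$.
\item One has $|F|_{\rho',s}\le\Theta\,|F|_{\rho,s'}$, provided every monomial of $F$, with modes $|j_1|\ge\dots\ge|j_q|$, satisfies
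$(\rho'/\rho)^{q-2}\exp\big(-(s-s')(\sum_i|j_i|^\theta-2|j_1|^\theta)\big)\le\Theta$. Here $s'\le s$.
\end{enumerate}
As in \cite{Bou05}, zero momentum and concavity give $\sum_i|j_i|^\theta-2|j_1|^\theta\ge(2-2^\theta)|j_3|^\theta$.

Let $L=\ln(1/\delta)$, $K=\lceil L^{2/\theta}\rceil$ and $d=\lfloor cL/\ln L\rfloor$, with $c$ small. We retain the monomials of degree larger than $d$, those with
$|j_3|>K$, and those whose index has zero fold. Consider any other monomial, and let $j$ be the largest element in the support of its fold. If $j>4dK^2$, the modes
above $K$ contribute at least $j$ to the modulus of the divisor, and the others at most $2dK^2$. If $j\le4dK^2$, Lemma \ref{lemNR} bounds the divisor from below by $\gamma(4dK^2)^{-10d}$.
In both cases the divisor is at least $\delta^{1/2}$ in modulus.

Take $\rho=\delta^{1/2}$. On the ball of radius $4\rho$ the quartic term of \eqref{ham} has norm $O(\delta)$, both for $s$ and for $s/2$. By (1), the iteration in the proof of Lemma \ref{averaging} can be
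run for $\lceil L^2\rceil$ steps in both norms, with the same generating functions. The resulting map and its inverse are $\mathrm{id}+O(\|u\|_s^3/\rho^2)$, so they move
the points of the ball of radius $3\delta$ by $O(\delta^2)$. In the new Hamiltonian, the monomials with zero fold commute with $\|u\|_s^2$. By (2), all the other terms have $|\cdot|_{3\delta,s}$ norm at most
\[
\delta^{(d-2)/2}+e^{-cK^\theta}+2^{-L^2}\le e^{-cL^2/\ln L}\,.
\]
Hence, in the new variables, $\big|\frac d{dt}\|u\|_s\big|\le3\delta e^{-cL^2/\ln L}$ as long as $\|u\|_s\le3\delta$. This gives the lower bound in \eqref{twosided}. \qed

\appendix
\section{Technical Lemmata}

\begin{lemma}{\bf (Blocks of prescribed frequency).}\label{digit}
There is an absolute constant $\td_0$ with the following property. Let $L$ be large, $J=L^{24}$, $\td_0\le\td\le6L$, and let $X\in[J,1.1J]$ be an integer. Then there are
$M\le\td^2$, numbers $\epsilon_0,\dots,\epsilon_M\in\{0,\pm1\}$, and $L^6$ positive integers $Q\le X/(4M)$ such that $\sum_q\epsilon_q(X+Qq)^l=0$ for $l=0,1,2$, and
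\[
\Big|\sum_q\epsilon_q\phi(X+Qq)\Big|=(1+O(L^{-4}))J^{-2}e^{-\td}\,,\qquad\Big|\sum_q\epsilon_q\chi(X+Qq)\Big|\le CJ^{-6}e^{-\sqrt\td}\,.
\]
\end{lemma}

\begin{proof}
Let $M=\lfloor c_1\td^2\rfloor$, with $c_1$ small. The power sums of orders $0,\dots,K-1$ of a subset of $\{0,\dots,M\}$ take at most $(M+2)^{K^2}$ joint values. This is less than $2^{M+1}$
for some $K\ge c\,\td/\sqrt{\ln\td}\ge3$. So two distinct subsets have the same power sums. After subtracting their indicators, translating, and changing sign if necessary, we get
$\epsilon_0=1$ and $\sum\epsilon_qq^l=0$ for $l<K$.

The function $f(Q)=\sum\epsilon_q\phi(X+Qq)$ is holomorphic for $|Q|\le Q_1:=X/(2M)$ and vanishes to order $K$ at $0$. By Schwarz's lemma,
\begin{equation}\label{schwarz}
|f(Q)|\le CMJ^{-2}(|Q|/Q_1)^K\,.
\end{equation}
The same argument bounds the sum involving $\chi$ by $CMJ^{-6}2^{-K}$ for $|Q|\le Q_1/2$, as required. Put $\lambda=J^{-2}e^{-\td}$. For $0\le Q\le L^{12}$,
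\eqref{schwarz} gives $|f(Q)|\le J^{-2}L^{-K}<\lambda$.

We claim that $|f|$ reaches the value $\lambda$ on $[0,Q_1/2]$. For $\operatorname{Re}w\ge1/4$ and $q\ge0$ we have
\[
|w^2+q|=|w+\ii\sqrt q|\,|w-\ii\sqrt q|\ge\tfrac14\max\{|w|,\sqrt q\}\,.
\]
Hence $|1+q/w^2|\ge1/(5\sqrt M)$ for $q\le M$, and the function
\[
G(w):=\frac{2X^2}{\tm w^4}\sum_q\epsilon_q\,\phi\big(X+Xq/w^2\big)=\sum_q\epsilon_q\frac{1+o(1)}{(w^2+q)^2}
\]
is holomorphic on this half-plane. The points $w^2+q$ are spaced by $1$ on a line and have modulus at least $1/16$, so $|G|\le C$. The term $q=0$ shows that $|G(1/2)|\ge1$.

Let $\Sigma=[2\sqrt M,3\sqrt M]$. The average over $w'\in\Sigma$ of the Green function $\ln|(w+w'-1/2)/(w-w')|$ is bounded by an absolute constant and is harmonic off $\Sigma$.
It vanishes on $\operatorname{Re}w=1/4$ and is at least $c/\sqrt M$ at $w=1/2$. So the harmonic measure of $\Sigma$ seen from $1/2$ is at least $c/\sqrt M$. By the two-constants
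theorem, $\max_\Sigma|G|\ge e^{-C\sqrt M}\ge e^{-\td}$ if $c_1$ is small. Since $X/w^2\le Q_1/2$ on $\Sigma$, the claim follows.

Let $Q_*\in(L^{12},Q_1/2]$ be the first positive point where $|f|=\lambda$. By \eqref{schwarz}, a Taylor polynomial of $f$ of degree $C\td$ approximates $f$ within $\lambda$ for $|Q|\le3Q_1/4$.
Markov's inequality for this polynomial on $[0,Q_*]$, and Cauchy's estimate for the error, give $|f'|\le C\td^2\lambda/Q_*\le CL^{-10}\lambda$ on $[0,Q_*]$. The $L^6$ integers
preceding $Q_*$ have the required properties.
\end{proof}

A \emph{tree with $d$ idle leaves} is defined like a tree, with $d$ further unlabelled leaves. These are not counted in the sets $U_e$, and we require $|U_e|\ge2$ for every internal edge.
The number $d$ is even, because the total number of leaves is. Let $\cW_d$ be the sum of the weights $\prod_e|D(U_e)|^{-1}$ of these trees, so that $\cW_0=\cW$.

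\begin{lemma}{\bf (Removing idle leaves).}\label{idle}
For $d\ge2$ we have $\cW_d\le n^C\,\cW_{d-2}$.
\end{lemma}

\begin{proof}
We construct a map from trees with $d$ idle leaves to trees with $d-2$ idle leaves. It is at most $n^C$-to-one, and it lowers the weight by a factor at most $n^C$. Trees are rooted at their centre.

Suppose first that some vertex carries two idle leaves. Its other two edges are internal and have the same set $U$. Delete the vertex with its two idle leaves, and merge these edges. The weight increases.
The original tree is determined by the new one and by $U$, for which there are at most $2n$ possibilities.

Suppose now that each vertex carries at most one idle leaf. We claim that some vertex $v$, other than the centre, carries two leaves which are not hard. If some internal vertex has no hard wave
below it, take a deepest such vertex. Otherwise all the soft and idle leaves hang directly on the skeleton. Its branch points carry at most two of them in total, and any other internal vertex of the skeleton will do.

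Select two such leaves of $v$, including the idle one if $v$ has one. Delete them together with $v$, and merge the other two edges of $v$. One or two soft waves have been removed. Put each of them in the place of a
remaining idle leaf. The new tree has $d-2$ idle leaves, at most one at each vertex, so the condition $|U_e|\ge2$ still holds. The original tree is determined by the new one, the moved waves and the merged edge.

One factor $|D|^{-1}\le1$ has disappeared. The other sets $U_e$ have changed by at most two soft waves, and only along at most three paths issuing from the centre. Along each path the original
sets $U_e$ are strictly nested. By \eqref{ratio}, the weight has decreased by a factor at most $\prod_{j\le n+2}(1+C/j)^3\le n^C$.
\end{proof}

\end{document}
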